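\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\clc}{\mathcal{C}}
\newcommand{\clh}{\mathcal{H}}
\newcommand{\clk}{\mathcal{K}}
\newcommand{\clo}{\mathcal{O}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\NI}{\noindent}

\newtheorem{Theorem}{\sc Theorem}[section]
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\newtheorem{Corollary}[Theorem]{\sc Corollary}
\newtheorem{Statement}{\sc Statement}

\begin{document}

\title{Hankel Module Maps, Carleson Measures and Similarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H^2_m$ denote the Drury-Arveson (DA) module on the unit ball of $\mathbb{C}^m$. We determine all bounded module maps from $H^2_m$ to its dual module, a target to which the commutant lifting theorem does not apply once $m>1$. Such a map is a Hankel form $(f,g)\mapsto\la fg,b\ra$. We prove that this form is bounded if and only if
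$$|D^Nb(z)|^2(1-|z|^2)^{2N-m}\,dV(z)$$
is a Carleson measure for $H^2_m$, where $D=I+\sum z_j\partial_j$ and $2N\geq m$. This is the Nehari-Fefferman theorem for the DA space. On the way we characterize the Carleson measures of every separable normalized complete Nevanlinna-Pick space, including $H^2_\infty$, by two conditions on balls and with absolute constants. Finally, we decide when a Foguel-Hankel extension of $H^2_m$ by its dual is similar to the direct sum, which extends to all $m$ the theorem of Peller, Bourgain and Aleksandrov-Peller.
\end{abstract}

\maketitle

\section{Introduction}

The theorems of Nehari \cite{Ne} and Fefferman \cite{FS} together say that a Hankel form $\la fg,b\ra$ is bounded on the Hardy space of the disk exactly when $|b'|^2(1-|z|^2)\,dA$ is a Carleson measure. In the language of Hilbert modules, they list the module maps from the Hardy module to its dual, which is the module defined by the backward shift. They also underlie the solution of the similarity problem for scalar Foguel-Hankel operators (see \cite{Pe}, \cite{Bo}, \cite{AP}).

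Douglas, Foias and Sarkar \cite{DFS} studied splitting and similarity for the Drury-Arveson (DA) module $H^2_m$ (see \cite{Dr}, \cite{Ar}) by means of the commutant lifting theorem (CLT), which describes the module maps between quotients of DA-modules. They showed that if such a quotient is similar to a DA-module, then the quotient map splits. For $m=1$ the dual of the Hardy module is again contractive, and Nehari's theorem is a case of the CLT. For $m>1$ the dual of $H^2_m$ is not even similar to a row contraction, and the CLT gives no information about maps into it.

In this paper we find these maps. Our main result, Theorem \ref{main}, is that the form $\la fg,b\ra$ is bounded on $H^2_m\times H^2_m$ if and only if
\begin{equation}\label{intro}
\int_{\B^m}|f|^2\,|D^Nb|^2(1-|z|^2)^{2N-m}\,dV\leq C\|f\|^2\qquad(f\in H^2_m).
\end{equation}
Richter and Sunkes \cite{RS} proved that this Carleson condition is sufficient. As far as we know, its necessity has been open for every $m>1$. The corresponding theorem for the Hardy space of the sphere is due to Coifman, Rochberg and Weiss \cite{CRW}, and for the Dirichlet space to Arcozzi, Rochberg, Sawyer and Wick \cite{ARSW}. A real variable counterpart is due to Maz'ya and Verbitsky \cite{MV}. The last two proofs rest on capacitary potentials. We proceed differently: we test the form on its own symbol and use M\"obius invariance.

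Section 2 fixes the notation and proves two inequalities. In Section 3 we characterize Carleson measures. For finite $m$, characterizations were obtained by Arcozzi, Rochberg and Sawyer \cite{ARS}, Tchoundja \cite{Tc} and Volberg and Wick \cite{VW}, with constants that depend on $m$. We need a criterion with a weaker testing hypothesis, and the one we prove, Theorem \ref{carleson}, has absolute constants. It therefore covers $m=\infty$, and with it every separable normalized complete Nevanlinna-Pick space.

Section 4 contains the proof of the main result. In Section 5 we return to splitting and similarity. We show that a Foguel-Hankel extension of $H^2_m$ by its dual splits if and only if it satisfies Drury's inequality up to a constant, and that this happens if and only if $Db$ satisfies \eqref{intro} in place of $b$. The last section records two further consequences.

\section{Preliminaries}

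A Hilbert module over $\mathbb{C}[z_1,\ldots,z_m]$ is a Hilbert space with a commuting $m$-tuple $T$ of bounded operators, a polynomial $p$ acting as $p(T)$. Two modules are \textit{similar} if there is a bounded invertible module map between them. For $a$ in the open unit ball $\B^m$ put
$$K_a(z)=(1-\la z,a\ra)^{-1},\qquad k_a=(1-|a|^2)^{1/2}K_a.$$
The DA-module $H^2_m$ has the reproducing kernel $K_a(z)$, and $\|\cdot\|$ and $\la\cdot,\cdot\ra$ without a subscript refer to it. Multiplication by $\varphi$ on $H^2_m$ is written $M_\varphi$. We assume $m<\infty$, except in the next theorem and in Section 3, where $\B^\infty$ is the unit ball of $\ell^2$.

\begin{Theorem}\label{AM} \textsf{(Agler-McCarthy \cite{AM})}
A separable Hilbert function space with an irreducible complete Nevanlinna-Pick kernel, normalized at a point, is the restriction of $H^2_\infty$ to a subset of $\B^\infty$, after a relabeling of the points.
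\end{Theorem}

For an integer $s\geq1$ let $\clh_s$ be the space with kernel $K_a(z)^s$, so that $\clh_1=H^2_m$. If $F=\sum F_l$ is the homogeneous expansion, then
\begin{equation}\label{norm}
\|F\|_s^2=\sum_{l\geq0}\omega_s(l)\|F_l\|^2,\qquad \omega_s(l)=\frac{(s-1)!}{(l+1)\cdots(l+s-1)}.
\end{equation}
For $s>m$ this is the norm of $L^2(v_s)$, where $v_s$ is the probability measure proportional to $(1-|z|^2)^{s-m-1}dV$. By the Schur product theorem, a multiplier of $H^2_m$ multiplies each $\clh_s$ with no larger norm. Let $R=\sum z_j\partial_j$ and $D=I+R$. The symbols $\lesssim$ and $\approx$ hide constants that depend only on $m$ and on the integer indices involved. We use the standard relations
$$\|DF\|_{s+2}\approx\|F\|_s,\qquad \|RF\|_{s+2}\lesssim\|F\|_s,$$
$$\|F\|_{s+1}\leq\|F\|_s,\qquad \|FG\|_{s+t}\leq\|F\|_s\|G\|_t,$$
and the Leibniz rule
\begin{equation}\label{leib}
D^n(FG)=\sum_{j=0}^n\binom nj (R^jF)(D^{n-j}G).
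\end{equation}
If $s,t>m$ have the same parity, the Cauchy-Schwarz inequality gives
\begin{equation}\label{CS}
\int|FG|\,dv_{(s+t)/2}\lesssim\|F\|_s\|G\|_t.
\end{equation}
Since $(D+I)(fg)=fDg+gDf$, formula \eqref{norm} also gives
\begin{equation}\label{pair}
\la fg,b\ra=\la fg,Db\ra_2=\tfrac12\la fDg+gDf,Db\ra_3 .
\end{equation}
For polynomials $f$ and $g$ these pairings make sense for any holomorphic $b$.

Let $\clo$ be the algebra of functions holomorphic near the closed ball. Each $\varphi\in\clo$ is the limit of its Taylor polynomials in multiplier norm. We write $b_\rho(z)=b(\rho z)$ for $0\leq\rho<1$. This dilation is the Poisson average of the rotations $b(e^{\ii\theta}z)$. If $\varphi_a$ is the involutive automorphism of $\B^m$ exchanging $0$ and $a$, then by \cite[Theorem 2.2.2]{Ru}
$$U_a^{(s)}F=k_a^s\cdot(F\circ\varphi_a)$$
is a self-adjoint unitary operator on $\clh_s$. It preserves $\clo$, and
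\begin{equation}\label{mob}
U_a^{(s+t)}(FG)=(U_a^{(s)}F)(U_a^{(t)}G),\qquad U_a^{(1)}k_a=1.
\end{equation}

For a word $\alpha=j_1\cdots j_l$ in the letters $1,\ldots,m$ put $z^\alpha=z_{j_1}\cdots z_{j_l}$ and $|\alpha|=l$. Since $\sum_\alpha z^\alpha\overline{a^\alpha}=K_a(z)$, the family $\{z^\alpha\}$ is a Parseval frame for $H^2_m$. Thus, with $\hat f(\alpha)=\la f,z^\alpha\ra$,
\begin{equation}\label{frame}
f=\sum\hat f(\alpha)z^\alpha,\qquad \|f\|^2=\sum|\hat f(\alpha)|^2,\qquad\Big\|\sum c_\alpha z^\alpha\Big\|^2\leq\sum|c_\alpha|^2 .
\end{equation}

The \textit{dual module} $(H^2_m)'$ is the space of bounded linear functionals on $H^2_m$, with the action $(M_p'\ell)(g)=\ell(pg)$. For its tuple $T$, the norm of $\sum_{|\alpha|=l}T^\alpha T^{\alpha*}$ is at least $\sum_{|\alpha|=l}\|z^\alpha\|^2=\binom{l+m-1}{l}$. Hence $T$ is not similar to a row contraction when $m>1$. A module map $H:H^2_m\to(H^2_m)'$ satisfies $(Hf)(g)=(H1)(fg)$ for polynomials $f,g$. So the bounded module maps are exactly the bounded \textit{Hankel operators}
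$$(H_bf)(g)=\la fg,b\ra.$$
Taking $f=1$ shows that $\|b\|\leq\|H_b\|$.

The first lemma is a form of the Sarason function inequality of Aleman, Hartz, McCarthy and Richter \cite{AHMR1}. We prove it by passing to noncommuting variables, in the manner of Jury and Martin \cite{JM}.

\begin{Lemma}\label{square}
For $p,q\in\clo$ one has $\|pq\|^2\leq2\re\la M_p^*p,M_q^*q\ra$. In particular,
$$\|b^2\|\leq\sqrt2\,\|H_b\|\,\|b\|\qquad(b\in\clo).$$
\end{Lemma}

\NI\textsf{Proof.} We may assume that $p$ and $q$ are polynomials. By \eqref{frame},
$$\|pq\|^2\leq\sum_\eta\Big|\sum_{\alpha\beta=\eta}\hat p(\alpha)\hat q(\beta)\Big|^2=\sum_{\alpha\beta=\alpha'\beta'}\hat p(\alpha)\hat q(\beta)\overline{\hat p(\alpha')\hat q(\beta')}.$$
If $|\alpha'|\geq|\alpha|$, then $\alpha'=\alpha\gamma$ and $\beta=\gamma\beta'$ for a unique word $\gamma$. Now
$$\sum_{\beta'}\hat q(\gamma\beta')\overline{\hat q(\beta')}=\la q,z^\gamma q\ra=\la M_q^*q,z^\gamma\ra,$$
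and the same formula applies to $p$ because $z^{\alpha\gamma}=z^{\gamma\alpha}$. So the terms with $|\alpha'|\geq|\alpha|$ add up to $\la M_q^*q,M_p^*p\ra$. Those with $|\alpha'|\leq|\alpha|$ give the conjugate, and those counted twice give $\|p\|^2\|q\|^2\geq0$. This proves the first claim. The second follows because $|\la f,M_b^*b\ra|=|\la fb,b\ra|\leq\|H_b\|\|f\|\|b\|$. \qed

\medskip

Call $W\in\clo$ \textit{accretive} if $\re M_W\geq\varepsilon I$ for some $\varepsilon>0$. Then $\re W\geq\varepsilon$ on the closed ball, so $W^{\pm\ii}\in\clo$. Von Neumann's inequality for the right half-plane gives
\begin{equation}\label{imag}
\|M_{W^{\pm\ii}}\|\leq e^{\pi/2}.
\end{equation}

\begin{Lemma}\label{Ka}
Uniformly in $a\in\B^m$ and $F\in\clo$,

(i) $\|K_aF\|_{s+2}\lesssim\|F\|_s$ for $s\geq1$, and

(ii) $\|K_aDF\|_{s+2}\approx\|K_aF\|_s$ for $s\geq3$.
\end{Lemma}

\NI\textsf{Proof.} Note that $RK_a=K_a(K_a-1)$. The function $1/K_a$ is accretive, so \eqref{imag} bounds the multiplier norms of $u=K_a^{\ii}$ and $u^{-1}$. Part (i) now follows from $\ii(K_a-1)F=u^{-1}R(uF)-RF$.

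Put $G=K_aDF$. Then $G=D(K_aF)-(K_a-1)K_aF$, so $\|G\|_{s+2}\lesssim\|K_aF\|_s$ by (i). Conversely,
$$F(z)=\int_0^1(DF)(\tau z)\,d\tau=\int_0^1(1-\tau\la z,a\ra)G(\tau z)\,d\tau,$$
and $K_a(z)(1-\tau\la z,a\ra)=1+(1-\tau)(K_a(z)-1)$. Therefore
$$K_aF=D^{-1}G+(K_a-1)\,D^{-1}(D+I)^{-1}G .$$
Since $\|D^{-1}(D+I)^{-1}G\|_{s-2}\lesssim\|G\|_{s+2}$ and $s-2\geq1$, part (i) gives the reverse inequality. \qed

\section{Carleson measures for complete Nevanlinna-Pick modules}

In this section $1\leq m\leq\infty$ and all constants are absolute. Let $X$ be a subset of $\B^m$ and $\mu$ a finite positive Borel measure on $X$. Denote by $[\mu]$ the least constant in
$$\int_X|g|^2\,d\mu\leq[\mu]\,\|g\|^2\qquad(g\in H^2_m).$$
If $[\mu]<\infty$, then $\mu$ is a \textit{Carleson measure} for the restriction of $H^2_m$ to $X$. By Theorem \ref{AM} this setting includes all the spaces named there. For $x,y\in X$ and $r>0$ put
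$$\kappa(x,y)=\re K_y(x),\qquad d(x,y)=|K_y(x)|^{-1/2},\qquad Q(x,r)=\{w\in X:d(x,w)<r\}.$$
These depend only on the kernel on $X$. We call the ball $Q(x,r)$ \textit{regular} if
$$\mu(Q(x,2^jr))\leq8^j\mu(Q(x,r))\qquad(j=0,1,2,\ldots).$$

\begin{Theorem}\label{carleson}
Let $A$ be the least constant such that every ball $Q=Q(x,r)$ satisfies
\begin{align}
\mu(Q)&\leq A\,r^2,\label{growth}\\
\int_Q\int_Q\kappa(y,w)\,d\mu(y)\,d\mu(w)&\leq A\,\mu(Q).\label{energy}
\end{align}
Then $A/4\leq[\mu]\leq CA$ for an absolute constant $C$. The upper bound remains valid if \eqref{energy} is required only for regular balls.
\end{Theorem}

The reduction to the positive kernel $\kappa$ is taken from \cite{ARS}. The proof is a good-$\lambda$ argument of the kind used for non-doubling measures (cf. \cite{To}), with the modified maximal function of Nazarov, Treil and Volberg \cite{NTV}. We find regular balls by enlarging a stopping radius. Vitali's covering argument then suffices, and the dimension plays no role.

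The function $d$ satisfies the triangle inequality \cite[Proposition 5.1.2]{Ru}, although $d(x,x)>0$. It is elementary that
\begin{equation}\label{elem}
0<\kappa\leq d^{-2},\qquad d<2,\qquad 1-|x|^2\leq2d(x,y)^2,\qquad|x-y|^2\leq2d(x,y)^2 .
\end{equation}
A \textit{dyadic} number is an integer power of $2$.

\begin{Lemma}\label{geom}
(i) If $d(x,y)<r$ and $d(x,w)\geq2r$, then $$|\kappa(x,w)-\kappa(y,w)|\leq16\,r\,d(x,w)^{-3}.$$

(ii) A family of balls of positive measure with dyadic radii at most $2$ has a countable disjoint subfamily $\{Q(x_j,r_j)\}$ such that the balls $Q(x_j,2r_j)$ cover the centers of the whole family.

(iii) Assume \eqref{growth} with $A=1$. If $G$ is a Borel set and $P_G(z)=\int_G\kappa(z,w)\,d\mu(w)$ is at most $2$ on $G$, then $P_G\leq82$ on $X$.
\end{Lemma}

\NI\textsf{Proof.} (i) By \eqref{elem},
$$|\la x-y,w\ra|\leq|x-y||w-x|+|\la x-y,x\ra|\leq2r\,d(x,w)+3r^2\leq4r\,d(x,w).$$
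Divide by $d(x,w)^2d(y,w)^2$ and use $d(y,w)\geq d(x,w)/2$.

(ii) Choose a maximal disjoint family among the balls of radius $2$, extend it maximally by balls of radius $1$, and so on. The result is countable because $\mu$ is finite. Each $Q(x,r)$ in the original family meets a chosen $Q(x_j,r_j)$ with $r_j\geq r$, and then $d(x_j,x)<2r_j$.

(iii) We may assume $G\neq\emptyset$. Given $z$, the number $r=\inf_{w\in G}d(z,w)$ is positive by \eqref{elem}. Pick $y\in G$ with $d(z,y)<2r$. The set $G\cap Q(z,4r)$ contributes at most $r^{-2}(4r)^2=16$ to $P_G(z)$. By (i), the rest contributes at most
$$P_G(y)+32r\sum_{j\geq2}(2^jr)^{-3}(2^{j+1}r)^2\leq66 .$$
Adding the two bounds proves (iii). \qed

\medskip

We also need a test function. For $x\in X$ and $r>0$ set $t=(1+r^2)^{-1}$ and
\begin{equation}\label{psi}
\psi(w)=(1-t)K_{tx}(w)=\frac{r^2}{r^2+1-\la w,x\ra}.
\end{equation}
Then $\|\psi\|^2\leq1-t\leq r^2$, and $\|M_\psi\|\leq1$ by the geometric series. Moreover, $|\psi|\geq1/2$ on $Q(x,r)$, and $|\psi(w)|\leq r^2d(x,w)^{-2}$ everywhere.

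\medskip

\NI\textsf{Proof of Theorem \ref{carleson}.} Call $f$ \textit{admissible} if it is a bounded nonnegative Borel function supported in $\{|w|\leq\rho\}$ for some $\rho<1$. For such $f$ put
$$h=\int K_w\,f(w)\,d\mu(w)\in H^2_m,\qquad u(x)=\int\kappa(x,w)f(w)\,d\mu(w).$$
Then $u$ is bounded and
\begin{equation}\label{dual}
\la g,h\ra=\int gf\,d\mu,\qquad\|h\|^2=\int uf\,d\mu .
\end{equation}
If $\mu$ is a Carleson measure, it follows that $\int uf\,d\mu\leq[\mu]\int f^2d\mu$. Letting $f$ increase to the indicator of $Q$ gives \eqref{energy} with constant $[\mu]$. Testing on $\psi$ gives \eqref{growth} with constant $4[\mu]$.

For the converse assume that $\mu\neq0$, that \eqref{growth} holds with $A=1$, and that \eqref{energy} holds with $A=1$ for regular balls. It is enough to prove that
\begin{equation}\label{goal}
\|u\|_{L^2(\mu)}\leq C\|f\|_{L^2(\mu)}
\end{equation}
for admissible $f$. Indeed, \eqref{dual} then gives $|\int gf\,d\mu|\leq C^{1/2}\|g\|\|f\|_{L^2(\mu)}$, and we apply this to the four nonnegative parts of $\bar g\,1_{\{|w|\leq\rho\}}$.

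Define, with $0/0=0$,
$$f^*(x)=\sup_{r\ \mathrm{dyadic}}\frac1{\mu(Q(x,2r))}\int_{Q(x,r)}f\,d\mu .$$
Only $r\leq2$ matters, since $Q(x,2)=X$. By Lemma \ref{geom}(ii), $\mu\{f^*>\lambda\}\leq\lambda^{-1}\int f\,d\mu$. Also $f^*\leq\sup f$, so $\|f^*\|_{L^2(\mu)}\leq C\|f\|_{L^2(\mu)}$ by interpolation. We claim that for an absolute constant $C_0$, all $0<\delta<1/C_0$ and all $\lambda>0$,
\begin{equation}\label{good}
\mu\{u>\lambda,\ f^*\leq\delta\lambda\}\leq32\,\mu\{(1-C_0\delta)\lambda<u\leq\lambda\}.
\end{equation}
Granting this and integrating against $2\lambda\,d\lambda$, we get
$$\|u\|_{L^2(\mu)}^2\leq\delta^{-2}\|f^*\|_{L^2(\mu)}^2+32\big((1-C_0\delta)^{-2}-1\big)\|u\|_{L^2(\mu)}^2 .$$
The left side is finite, so a small choice of $\delta$ yields \eqref{goal}.

To prove \eqref{good}, fix $x$ with $u(x)>\lambda$ and $f^*(x)\leq\delta\lambda$. Let $L<C_0$ be a positive absolute constant to be chosen below, and put
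$$u_t=\int_{d(x,w)\geq t}\kappa(x,w)f(w)\,d\mu(w).$$
Then $u_t=u(x)$ for small $t$, and $u_2=0$. For dyadic $t$,
\begin{equation}\label{step}
0\leq u_t-u_{2t}\leq t^{-2}\mu(Q(x,4t))\,\delta\lambda\leq16\,\delta\lambda .
\end{equation}
Let $r_0\leq2$ be the least dyadic number with $u_{r_0}\leq(1-L\delta)\lambda$. By \eqref{step}, $u_{r_0}>(1-(L+16)\delta)\lambda$. Among the dyadic numbers $r\geq r_0$ choose one that maximizes $\mu(Q(x,r))/r^3$. Then $r\leq2$, and $Q=Q(x,r)$ is a regular ball of positive measure. For dyadic $t\geq r_0$ we have
$$\mu(Q(x,t))\leq(t/r)^3\mu(Q)\leq t^3/r .$$
Inserting this in \eqref{step} and summing over $r_0\leq t\leq r$ gives $u_{r_0}-u_{2r}\leq128\,\delta\lambda$. Hence
\begin{equation}\label{level}
(1-(L+144)\delta)\lambda<u_{2r}\leq(1-L\delta)\lambda .
\end{equation}

For $y\in Q$ let $\tilde u(y)=\int_{Q(x,2r)}\kappa(y,w)f(w)\,d\mu(w)\geq0$. By Lemma \ref{geom}(i),
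\begin{equation}\label{far}
|u(y)-\tilde u(y)-u_{2r}|\leq16r\sum_{j\geq1}(2^jr)^{-3}(2^{j+2}r)^2\delta\lambda=256\,\delta\lambda .
\end{equation}
Let $G=\{y\in Q:P_Q(y)\leq2\}$. Since $Q$ is regular, \eqref{energy} gives $\mu(G)\geq\mu(Q)/2$. On $G$ we have $P_G\leq P_Q\leq2$. So by the symmetry of $\kappa$ and Lemma \ref{geom}(iii),
$$\int_G\tilde u\,d\mu=\int_{Q(x,2r)}P_G\,f\,d\mu\leq82\,\delta\lambda\,\mu(Q(x,4r))\leq C_1\delta\lambda\,\mu(Q),$$
where $C_1=82\cdot64$. Thus $\tilde u\leq4C_1\delta\lambda$ on a subset of $G$ of measure at least $\mu(Q)/4$. Take $L=4C_1+256$ and $C_0=L+400$. By \eqref{level} and \eqref{far}, this subset lies in $S=\{(1-C_0\delta)\lambda<u\leq\lambda\}$. Consequently,
$$\mu(Q(x,2r))\leq8\mu(Q)\leq32\,\mu(Q\cap S).$$
Every $x$ in the set on the left of \eqref{good} is the center of such a ball. Lemma \ref{geom}(ii) now gives \eqref{good}. \qed

\medskip

The following test on kernel functions is the form in which we use the theorem. Its converse holds with $A=[\mu]$ by the Cauchy-Schwarz inequality.

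\begin{Corollary}\label{test}
Let $m<\infty$ and let $\mu$ be a finite positive measure on $\B^m$ such that
$$\Big|\int f\,\overline{k_a}\,d\mu\Big|^2\leq A\,\|f\|^2\int|k_a|^2\,d\mu\qquad(a\in\B^m,\ f\in\clo).$$
Then $[\mu]\leq CA$ for an absolute constant $C$.
\end{Corollary}

\NI\textsf{Proof.} Let $Q=Q(x,r)$, take $\psi$ from \eqref{psi}, and put $\nu=|\psi|^2\mu$. The hypothesis holds with $\psi$ in place of $k_a$. The choice $f=\psi$ gives $\nu(\B^m)\leq Ar^2$, so $\mu(Q)\leq4Ar^2$. The choice $f=\psi p$ gives $|\int p\,d\nu|^2\leq A\,\nu(\B^m)\|p\|^2$ for polynomials $p$. By \eqref{frame}, for $\rho<1$,
$$\iint\re\frac1{1-\rho\la y,w\ra}\,d\nu(y)\,d\nu(w)=\sum_\alpha\rho^{|\alpha|}\Big|\int z^\alpha d\nu\Big|^2\leq A\,\nu(\B^m).$$
The integrand is positive and $|\psi|\geq1/2$ on $Q$. So Fatou's lemma bounds the left side of \eqref{energy} by $16A\,\nu(\B^m)$. If $Q$ is regular, then
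$$\nu(\B^m)\leq\mu(Q)+\sum_{j\geq0}16^{-j}\mu(Q(x,2^{j+1}r))\leq17\mu(Q),$$
and Theorem \ref{carleson} applies. \qed

\section{Hankel module maps over $\mathbb{C}[z_1,\ldots,z_m]$}

Let $b$ be holomorphic on $\B^m$. For an integer $N$ with $2N\geq m$ put
$$d\mu_{b,N}=|D^Nb|^2\,dv_{2N+1}.$$
Up to a normalization, this is the measure in \eqref{intro}. We compare four conditions on $b$, in which $f$ and $g$ range over the polynomials.

\begin{Statement}\label{S1}
The module map $H_b$ is bounded: $|\la fg,b\ra|\leq c_1\|f\|\|g\|$.
\end{Statement}

\begin{Statement}\label{S2}
The function $Db$ multiplies $H^2_m$ into $\clh_3$: $\|fDb\|_3\leq c_2\|f\|$.
\end{Statement}

\begin{Statement}\label{S3}
The measure $\mu_{b,N}$ is a Carleson measure: $\|fD^Nb\|_{2N+1}\leq c_3\|f\|$.
\end{Statement}

\begin{Statement}\label{S4}
The paraproduct form is bounded: $|\la fDg,Db\ra_3|\leq c_4\|f\|\|g\|$.
\end{Statement}

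Write $c_j(b)$ for the least constants. By \eqref{pair}, Statement \ref{S4} implies Statement \ref{S1}. The passage from Statement \ref{S3} to Statement \ref{S1} is the theorem of \cite{RS}, and the relation between Statements \ref{S2} and \ref{S3} belongs to the known theory of multipliers (cf. \cite{OF}). We include proofs of both. The new implication is that Statement \ref{S1} implies Statement \ref{S3}.

\begin{Theorem}\label{main}
For every $m<\infty$ and $2N\geq m$ the four statements are equivalent. The numbers $c_1(b),\ldots,c_4(b)$ are comparable, with constants depending only on $m$ and $N$.
\end{Theorem}

In the next three lemmas $b,f,g\in\clo$. We set
$$B=Db,\qquad\Lambda_a=\|k_aB\|_3,\qquad\Gamma=\sup_{a\in\B^m}\Lambda_a .$$
Repeated use of Lemma \ref{Ka}(ii) gives
\begin{equation}\label{Lam}
\|k_aD^jb\|_{2j+1}\approx\Lambda_a\qquad(j\geq1).
\end{equation}
The first lemma shows that $\Gamma$ controls all terms of lower order.

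\begin{Lemma}\label{lower}
For integers $t\geq3$ and $j\geq1$,
$$\|gD^jb\|_{t+2j}+\|gR^jb\|_{t+2j}+\|gb\|_{t+2}\lesssim\Gamma\|g\|_t .$$
\end{Lemma}

\NI\textsf{Proof.} We first treat $gD^jb$. Evaluating $k_aD^jb$ at $a$ and using \eqref{Lam}, we find $|D^jb(a)|\lesssim\Gamma(1-|a|^2)^{-j}$. This settles the case $t>m$, in which both norms are integrals.

Next suppose that $2j+1>m$. Then
$$\|gD^jb\|^2_{t+2j}\approx\int|g|^2(1-|z|^2)^{t-1}d\mu_{b,j}.$$
The best constant that bounds this integral by $\|g\|_t^2$ is the norm on $L^2(\mu_{b,j})$ of the integral operator with the Hermitian kernel
$$\frac{(1-|z|^2)^{(t-1)/2}(1-|w|^2)^{(t-1)/2}}{(1-\la z,w\ra)^t}.$$
As $t\geq3$, \eqref{elem} bounds the modulus of this kernel by a constant times $|k_z(w)|^2$. By \eqref{Lam}, $\int|k_z|^2d\mu_{b,j}\lesssim\Gamma^2$. Schur's test settles this case.

In general, \eqref{leib} gives
$$\|gD^jb\|_{t+2j}\approx\|D^m(gD^jb)\|_{t+2j+2m}\lesssim\sum_{l=0}^m\|(R^lg)D^{j'}b\|_{t'+2j'},$$
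where $t'=t+2l$ and $j'=j+m-l$. Since $t'+2j'+1>2m$, each term falls under one of the two cases, and $\|R^lg\|_{t'}\lesssim\|g\|_t$.

Finally, $b=\int_0^1B_\tau\,d\tau$ is an average of rotations of $B$. So its norm as a multiplier from $\clh_t$ to $\clh_{t+2}$ is at most that of $B$. The estimate for $R^jb=(D-I)^jb$ follows from the other two. \qed

\medskip

Write $v=v_{2m+3}$ and $\mu=\mu_{b,m+1}=|D^mB|^2v$. Lemma \ref{lower} and \eqref{leib} give, for every $N\geq1$,
\begin{align}
\|D^{N-1}(fB)-fD^Nb\|_{2N+1}&\lesssim\Gamma\|f\|,\label{e1}\\
\|D^m(bg)-bD^mg\|_{L^2(v)}&\lesssim\Gamma\|g\|_3.\label{e2}
\end{align}
With $c=2/(2m+2)!$, formula \eqref{norm} shows that $\omega_3(l)-c(l+1)^{2m}\omega_{2m+3}(l)$ is $O((l+1)^{-3})$. Therefore
\begin{equation}\label{e3}
\Big|\la F,G\ra_3-c\int D^mF\,\overline{D^mG}\,dv\Big|\lesssim\|F\|_5\|G\|_3 .
\end{equation}

The next lemma is the step in which the Hankel form is tested on its own symbol.

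\begin{Lemma}\label{self}
One has $\Gamma\lesssim\|H_b\|$ and
$$|\la fB,k_aB\ra_3|\lesssim\|H_b\|\,\Lambda_a\,\|f\|\qquad(a\in\B^m).$$
\end{Lemma}

\NI\textsf{Proof.} Define $b^a\in\clo$ by $Db^a=U_a^{(2)}B$. By \eqref{pair} and \eqref{mob},
$$\la fg,b^a\ra=\la U_a^{(2)}(fg),B\ra_2=\la(U_a^{(1)}f)(U_a^{(1)}g),b\ra,$$
so $\|H_{b^a}\|=\|H_b\|$. Also $U_a^{(3)}(k_aB)=Db^a$, whence $\Lambda_a\approx\|b^a\|\leq\|H_b\|$. This proves the first assertion for every $b\in\clo$. Moreover,
$$\la fB,k_aB\ra_3=\la(U_a^{(1)}f)Db^a,Db^a\ra_3 .$$
It is therefore enough to prove, for every $b\in\clo$, that
\begin{equation}\label{origin}
|\la fB,B\ra_3|\lesssim\|H_b\|\,\|b\|\,\|f\| .
\end{equation}

Put $g=Df$, so that $\|g\|_3\approx\|f\|$. By \eqref{pair},
$$\la fB,B\ra_3=2\la fb,b\ra-\la bg,B\ra_3 ,$$
and the first term has the required bound. For the second, \eqref{e3}, Lemma \ref{lower} and \eqref{e2} give
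\begin{align*}
|\la bg,B\ra_3|&\lesssim\int|b|\,|D^mg|\,|D^mB|\,dv+\Gamma\|g\|_3\|B\|_3\\
&\lesssim\|f\|\big(\|bD^mB\|_{L^2(v)}+\Gamma\|b\|\big).
\end{align*}
Using \eqref{e2} with $B$ in place of $g$, we get
$$\|bD^mB\|_{L^2(v)}\lesssim\|bB\|_3+\Gamma\|b\| .$$
But $2bB=(D+I)(b^2)$, so $\|bB\|_3\approx\|b^2\|\lesssim\|H_b\|\|b\|$ by Lemma \ref{square}. Since $\Gamma\lesssim\|H_b\|$, this proves \eqref{origin}. \qed

\begin{Lemma}\label{transfer}
For $a\in\B^m$,
$$\Big|\la fB,k_aB\ra_3-c\int f\,\overline{k_a}\,d\mu\Big|\lesssim\Gamma\Lambda_a\|f\| .$$
\end{Lemma}

\NI\textsf{Proof.} We have $\|fB\|_5\lesssim\Gamma\|f\|$ by Lemma \ref{lower}, and $\|D^m(k_aB)\|_{L^2(v)}\approx\Lambda_a$. So \eqref{e3} and \eqref{e1} allow us to replace $\la fB,k_aB\ra_3$ by
$$c\int fD^mB\ \overline{D^m(k_aB)}\,dv=c\sum_{j=0}^m\binom mj\int fD^mB\ \overline{(R^jk_a)D^{m-j}B}\,dv,$$
with an error of the permitted size. The term $j=0$ is $c\int f\overline{k_a}\,d\mu$.

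Let $j\geq1$. Since $RK_a=K_a(K_a-1)$ and $|K_a|\geq1/2$, we have $|R^jk_a|\lesssim|K_a|^j|k_a|$. We move one factor $|K_a|$ over to $f$ and apply \eqref{CS}. The $j$-th integral is then at most a constant times
$$\|K_afD^mB\|_{2m+5}\ \|K_a^{j-1}k_aD^{m-j}B\|_{2m+1}.$$
By Lemma \ref{lower} and Lemma \ref{Ka}(i), the first factor is $\lesssim\Gamma\|K_af\|_3\lesssim\Gamma\|f\|$. By Lemma \ref{Ka}(i), used $j-1$ times, and \eqref{Lam}, the second is $\lesssim\|k_aD^{m-j}B\|_{2(m-j)+3}\approx\Lambda_a$. \qed

\medskip

\NI\textsf{Proof of Theorem \ref{main}.} Each $c_j$ is subadditive, homogeneous, invariant under rotations, and lower semicontinuous for convergence of Taylor coefficients. Hence
$$c_j(b_\rho)\leq c_j(b)\leq\liminf_{\rho\to1}c_j(b_\rho),$$
and we may assume that $b\in\clo$.

Clearly $\Gamma\leq c_2$, and $\Gamma\lesssim c_3$ by \eqref{Lam}. So \eqref{e1} shows that $c_2\approx c_3$ for every $N$ with $2N\geq m$. We may therefore take $N=m+1$, in which case $c_3^2=[\mu]$.

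By \eqref{Lam}, $\Lambda_a^2\approx\int|k_a|^2d\mu$. Lemmas \ref{self} and \ref{transfer} now give
$$\Big|\int f\,\overline{k_a}\,d\mu\Big|^2\lesssim c_1^2\,\|f\|^2\int|k_a|^2\,d\mu\qquad(a\in\B^m,\ f\in\clo).$$
By Corollary \ref{test}, $c_3\lesssim c_1$.

Since $c_1\leq c_4$ by \eqref{pair}, it remains to show that $c_4\lesssim c_3$. Put $G=Dg$. We have $\|fG\|_5\leq\|f\|\|G\|_3$ and $\|B\|_3\leq\Gamma\lesssim c_3$. By \eqref{e3} and \eqref{leib}, it suffices to bound
$$I_j=\int|R^jf|\,|D^{m-j}G|\,|D^mB|\,dv\qquad(0\leq j\leq m).$$
The first two factors lie in $\clh_{2j+1}$ and $\clh_{2(m-j)+3}$, with norms $\lesssim\|f\|$ and $\lesssim\|g\|$. Rename them $F_1\in\clh_p$ and $F_2\in\clh_q$ so that $p\leq q$. Then $p+q=2m+4$, so $q>m$, and \eqref{CS} gives
$$I_j\lesssim\|F_2\|_q\,\|F_1D^{m+1}b\|_{p+2m+2}\lesssim c_3\|F_2\|_q\|F_1\|_p .$$
The last inequality is Statement \ref{S3} if $p=1$, and Lemma \ref{lower} if $p\geq3$. \qed

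\medskip

Conditions \eqref{growth} and \eqref{energy}, applied to $\mu_{b,N}$, thus give an explicit test for the boundedness of $H_b$. We note two more consequences.

\begin{Corollary}\label{mult}
A holomorphic function $b$ is a multiplier of $H^2_m$ if and only if both $b$ and $H_b$ are bounded, and $\|M_b\|\approx\|b\|_\infty+\|H_b\|$.
\end{Corollary}

\NI\textsf{Proof.} By dilation we may assume $b\in\clo$. The identity $D(fb)=fDb+bRf$ shows that $c_2(b)\lesssim\|M_b\|$, and $\|b\|_\infty\leq\|M_b\|$ always holds. Conversely, \eqref{e2} gives $\|bRf\|_3\lesssim(\|b\|_\infty+\Gamma)\|f\|$. So the same identity yields $\|M_b\|\lesssim\|b\|_\infty+c_2(b)$. Now apply Theorem \ref{main}. \qed

\begin{Corollary}
The operator $H_b$ is compact if and only if $H^2_m$ embeds compactly in $L^2(\mu_{b,N})$.
\end{Corollary}

\NI\textsf{Proof.} The second condition says that $f\mapsto fD^Nb$ is compact from $H^2_m$ to $\clh_{2N+1}$. If either operator is compact, it varies continuously in norm as $b$ is rotated. Then $b_\rho\to b$ in $c_1$ or in $c_3$. By Theorem \ref{main}, $b$ is a limit of polynomials in both norms, and for a polynomial both operators are compact. \qed

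\section{Extensions of Hilbert modules and similarity}

Suppose that $H_b$ is bounded. On $\clk_b=(H^2_m)'\oplus H^2_m$ define the \textit{Foguel-Hankel tuple}
$$T_j=\begin{pmatrix}M_{z_j}'&H_bM_{z_j}\\0&M_{z_j}\end{pmatrix}\qquad(j=1,\ldots,m).$$
Because $H_b$ is a module map, these operators commute, and
\begin{equation}\label{pT}
p(T)=\begin{pmatrix}M_p'&H_bM_{Rp}\\0&M_p\end{pmatrix}
\end{equation}
for every polynomial $p$. We obtain the exact sequence of Hilbert modules
\begin{equation}\label{seq}
0\longrightarrow(H^2_m)'\longrightarrow\clk_b\longrightarrow H^2_m\longrightarrow0 .
\end{equation}
For $m=1$, Peller \cite{Pe} proved that $T$ is polynomially bounded if $b'\in\mathrm{BMOA}$. Bourgain \cite{Bo} proved that $T$ is then similar to a contraction, and Aleksandrov and Peller \cite{AP} proved that the condition on $b'$ is necessary. For the homological point of view see \cite{CCFW}, and for recent work on operators of Foguel type see \cite{DDS}.

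The quotient in \eqref{seq} is a DA-module. For $m>1$, however, $\clk_b$ is never similar to a row contraction, so the splitting argument of \cite{DFS} is unavailable. Besides Theorem \ref{main} we need the following lemma. The inclusion of cones in its proof goes back to McCarthy and Putinar \cite{MP}.

\begin{Lemma}\label{cone}
If $0\neq f\in H^2_m$ and $\rho<1$, then $f_\rho$ is the difference of two accretive functions in $\clo$, each of norm at most $2\|f\|$.
\end{Lemma}

\NI\textsf{Proof.} Regard $H^2_m$ as a real Hilbert space, and let $\clc_0$ be the closed convex cone generated by the vectors $M_p^*p$ with $p$ a polynomial. Its dual cone is
$$\clc=\{W:\re\la Wp,p\ra\geq0\mbox{ for all polynomials }p\}.$$
By Lemma \ref{square}, $\clc_0\subseteq\clc$. Let $W_1$ be the point of $\clc_0$ nearest to $f$, and put $W_2=W_1-f$. Then $W_2\in\clc$ and $\re\la W_1,W_2\ra=0$, so $\|W_j\|\leq\|f\|$. The cone $\clc$ is invariant under rotations, hence under dilations. The two functions $(W_j)_\rho+\|f\|$ have the stated properties. \qed

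\begin{Theorem}\label{split}
Let $H_b$ be bounded and $2N\geq m$. The following are equivalent:

(i) the sequence \eqref{seq} splits;

(ii) $\clk_b$ is similar to the direct sum of the modules $(H^2_m)'$ and $H^2_m$;

(iii) there is a constant $C$ with $\|p(T)\|\leq C\|M_p\|$ for all polynomials $p$;

(iv) $|D^{N+1}b|^2(1-|z|^2)^{2N-m}dV$ is a Carleson measure for $H^2_m$.
\end{Theorem}

\NI\textsf{Proof.} Consider the further condition
\begin{equation}\label{half}
|\la gRf,b\ra|\leq C'\|f\|\|g\|\qquad(f,g\mbox{ polynomials}).
\end{equation}
Put $\tilde b=Db+b$. By \eqref{norm}, $2\la gDf,b\ra=\la gDf,D\tilde b\ra_3$. Since $H_b$ is bounded, \eqref{half} is equivalent to Statement \ref{S4} for $\tilde b$. By Theorem \ref{main}, this holds if and only if $H_{\tilde b}$ is bounded, that is, if and only if $H_{Db}$ is bounded. By the same theorem, the last condition is (iv).

If \eqref{half} holds, then $Y=H_bR$ extends to a bounded operator from $H^2_m$ to $(H^2_m)'$, and $YM_p=M_p'Y+H_bM_{Rp}$. By \eqref{pT}, $f\mapsto Yf\oplus f$ is a module map which splits \eqref{seq}. Thus (iv) implies (i). Clearly (i) implies (ii), and (ii) implies (iii) because $\|M_p'\|=\|M_p\|$.

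Finally, assume (iii). By \eqref{pT} and approximation by Taylor polynomials,
$$|\la(Rp)\,h\,g,b\ra|\leq C\|M_p\|\|h\|\|g\|\qquad(p,h,g\in\clo).$$
We use imaginary powers, a device from the one-variable theory (cf. \cite{AP}). For an accretive $W$ take $p=W^{\ii}$ and $h=W^{-\ii}W$. Then $(Rp)h=\ii RW$, and \eqref{imag} gives
$$|\la gRW,b\ra|\leq Ce^\pi\|W\|\|g\| .$$
By Lemma \ref{cone}, $|\la gRf_\rho,b\ra|\leq4Ce^\pi\|f\|\|g\|$ for all polynomials $f$ and $g$. Letting $\rho\to1$ proves \eqref{half}, and hence (iv). \qed

\medskip

The sequence does not always split. The function $b=\sum_{l\geq1}l^{-3/2}z_1^l$ is a multiplier, so $H_b$ is bounded by Corollary \ref{mult}. But $Db\notin H^2_m$, so (iv) fails.

\section{Concluding remarks}

The dual of the weak product $H^2_m\odot H^2_m$ is the space of symbols of bounded Hankel forms \cite{AHMR3}, and every element of the weak product is a single product $fg$ \cite{JM}. Theorem \ref{main} therefore identifies the dual of $\{fg:f,g\in H^2_m\}$ with the space defined by \eqref{intro}. This is the $H^1$-BMO duality for the DA space.

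In a normalized complete Nevanlinna-Pick space, a sequence $\{x_j\}$ is interpolating for the multiplier algebra if and only if it is weakly separated and $\sum\|K_{x_j}\|^{-2}\delta_{x_j}$ is a Carleson measure \cite{AHMR2}. Theorem \ref{carleson} replaces the second condition by inequalities between sums of values of the kernel.

The constants in Theorem \ref{main}, unlike those in Theorem \ref{carleson}, depend on $m$, because the proof passes through integral norms. Statements \ref{S1} and \ref{S2} both make sense for $m=\infty$, and we have not decided whether they are equivalent there.

\end{document}
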